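\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand\RR{\mathbb{R}}
\newcommand\sph{\mathbb{S}^2}
\newcommand\cI{\mathcal{I}}
\newcommand\cU{\mathcal{U}}
\newcommand\cE{\mathcal{E}}
\newcommand\cM{\mathcal{M}}
\newcommand\cB{\mathcal{B}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fr{\mathfrak{r}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}

\begin{document}

\title[Nonlinear instability of Schwarzschild--AdS]{The nonlinear instability of Schwarzschild--anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

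\begin{abstract}
We prove that the four-dimensional Schwarzschild--anti-de Sitter black hole, of any positive mass, is unstable in high order Sobolev spaces as a solution of the Einstein vacuum equation with the reflecting boundary condition. For every sufficiently large $s$ there are smooth initial data, arbitrarily close to those of the black hole in $H^s$, for which the $H^s$ norm of the curvature later becomes arbitrarily large, while the solution stays close to the black hole in $H^{s-1}$. This confirms, in the sense of Sobolev norm inflation, the non-rotating case of the instability conjectured by Holzegel and Smulevici. Such growth had been shown for a scalar model equation by Kehle and Moschidis.

The mechanism is a resonant blueshift. Two small gravitational waves, trapped near conformal infinity, raise the energy of a broken null geodesic at each reflection, and a wave packet following this geodesic is amplified.
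\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Einstein vacuum equation
\begin{equation}\label{eq:Ein}
\operatorname{Ric}(g)=-3g
\end{equation}
in four dimensions, near the Schwarzschild--anti-de Sitter (AdS) metric of mass $M>0$. With $x=1/r$, an ingoing null coordinate $v$, and the round metric $q$ on $\sph$, this metric is
$$
g_M=x^{-2}(-\Delta\,dv^2-2\,dv\,dx+q),\qquad \Delta=1+x^2-2Mx^3 .
$$
The event horizon lies at the positive root $x_+$ of $\Delta$, and the photon sphere at $x=1/(3M)$. The conformal boundary $\cI=\{x=0\}$ is time-like and carries the metric $h_0=-dv^2+q$. A perturbation $g$ satisfies the \emph{reflecting boundary condition} if $\hat g=x^2g$ is smooth up to $\cI$ and induces $h_0$ there. Local existence and uniqueness for this problem are due to Friedrich \cite{Fr1}.

For scalar waves on a fixed asymptotically AdS space, Vasy \cite{Va} proved well-posedness and showed that singularities follow the broken bicharacteristics of $\hat g$. On $g_M$, an open set of these rays stays forever between $\cI$ and the photon sphere. Holzegel and Smulevici \cite{HS1,HS2} showed that scalar waves consequently decay only logarithmically; see also Gannot \cite{Ga}. They conjectured that AdS black holes are nonlinearly unstable. The opposite expectation, for sufficiently regular perturbations, was put forward by Dias, Horowitz, Marolf and Santos \cite{DHMS}, on the ground that the frequencies of the trapped waves are not exactly resonant. Graf and Holzegel \cite{GH} proved linear stability of $g_M$, with a sharp logarithmic rate. Figueras and Rossi \cite{FR} gave numerical evidence of instability for slowly rotating black holes coupled to a scalar field. For pure AdS space and the Einstein--massless Vlasov system, instability was proved by Moschidis \cite{Mo}.

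The closest earlier result is that of Kehle and Moschidis \cite{KM}. They treat a cubic quasilinear scalar equation on the fixed background $g_M$, designed as a model of \eqref{eq:Ein}, and prove inflation of Sobolev norms for generic $M$. We prove norm inflation for \eqref{eq:Ein} itself, and for every $M$.

To state the result we use the null gauge of Section~\ref{sec:gauge}. In it the coordinates, the conformal factor $x$ and an orthonormal frame are determined by the spheres $v=\text{const}$ of $\cI$ and the null geodesics leaving them, so no gauge freedom remains. Fix a function $t=v+\tau(x)$ with space-like level sets $\Sigma_t$. Let $K=x^{-1}\operatorname{Weyl}(\hat g)$ be the rescaled Weyl tensor, let $\Gamma$ be the form of the conformal Cartan connection, which encodes $\hat g$ and its Levi-Civita connection $\nabla$, and put $\cU=(\Gamma,K)$. We write $\|\cdot\|_{s,t}$ for the sum of the $L^2(\Sigma_t)$ norms of all space-time derivatives of order at most $s$, and set
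$$
N_s(t)=\sum_{i\le s}\|\nabla^iK\|_{L^2(\Sigma_t)} .
$$

\begin{thm}\label{thm:main}
(See Theorem~\ref{thm:final}.) There is an integer $s_0$ with the following property. Let $M>0$, let $s\ge s_0$ be an integer, and let $\delta>0$. Then there are $T>0$, a number $x_1$ with $|x_1-x_+|<\delta$, and a smooth solution $g$ of \eqref{eq:Ein} on $\{0\le t\le T,\ x\le x_1\}$, which satisfies the reflecting boundary condition and has space-like inner boundary $\{x=x_1\}$, such that
\begin{enumerate}
\item the initial data extend to vacuum data on $x\le 2x_+$, and $\|\cU-\cU_M\|_{s,0}<\delta$ there;
\item $\|\cU-\cU_M\|_{s-1,t}<\delta$ for $0\le t\le T$;
\item $N_s(T)\ge 1/\delta$.
\end{enumerate}
\end{thm}

Thus $g_M$ is not Lyapunov stable in $H^s$. Since (iii) bounds the curvature itself from below, stability is not restored by allowing the mass and angular momentum to change.

\begin{rem}
The evolution loses no derivatives in these norms over bounded times, by Proposition~\ref{prop:local}(ii), so the growth is a long time effect. By (ii) in the theorem it is a transfer to high frequencies. We do not show that a singularity forms, or that the norm of a single solution is unbounded. We also do not claim that the data are small in $H^{s+1}$, and we do not treat rotating black holes.
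\end{rem}

We now describe the proof. We first excite two trapped gravitational waves of size $\ep$, with angular momenta $\ell$ and $2\ell$, where $\ep$ is a large negative power of $\ell$. After a small change of the mass, both are in exact resonance with one periodic broken null geodesic. A nearby geodesic then gains a fraction $\ep$ of its energy at each reflection. By the time $\ell/\ep$ its energy has grown exponentially in $\ell$, and so has the $H^s$ norm of a Gaussian beam following it.

The main difficulty is to show that the two waves survive this long. The usual energy estimate controls the solution only up to a time $\ell^{-C}/\ep$. To go further, we use the facts that the fundamental trapped modes cannot decay into two waves of lower frequency, and that their harmonics fall into spectral gaps. The only resonant processes left are those in which another wave absorbs or emits one of the two. Because the Einstein equation is variational, these conserve the wave action of the remainder, which is positive. The argument loses derivatives. This is harmless, since we may assume that $N_s\le1/\delta$: otherwise there is nothing to prove.

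Several of these ideas have precedents. Exponential growth along a blueshifted periodic ray is known for cavities with moving walls \cite{Co,LP}, and Sbierski \cite{Sb} related the energy of a Gaussian beam to that of its geodesic. Trapped quasimodes, with the mass as a parameter in resonance conditions, are used in \cite{KM}. The conservation of action is a form of the classical Manley--Rowe relations, and the energy in Section~\ref{sec:energy} is the canonical energy of \cite{HW}. The boundary condition for the even Regge--Wheeler field is known; see \cite{MP,GH}. The null gauge is standard in numerical work \cite{CY}, and our evolution system in it is modelled on Friedrich's.

The paper is organized as follows. Section~\ref{sec:gauge} contains the local theory. In Sections~\ref{sec:energy} and \ref{sec:nonres} we prove an energy estimate and a resolvent estimate for the linearized equation. The trapped waves are constructed in Section~\ref{sec:waves}, and followed through the nonlinear evolution in Section~\ref{sec:long}. In Section~\ref{sec:rays} we find the blueshifted ray. The theorem is proved in Section~\ref{sec:inflation}.

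\section{The null gauge and local estimates}\label{sec:gauge}

We produce initial data by disturbing the boundary metric for a bounded time. The constraints and the corner conditions then hold automatically.

Let $h$ be a Lorentzian metric on $\cI$, close to $h_0$, with $h^{-1}(dv,dv)=-1$. We say that $g$ is in \emph{null gauge with boundary metric $h$} if $\hat g=x^2g$ is smooth and Lorentzian up to $\cI$, and
$$
\hat g(\pa_x,\cdot)=-dv,\qquad \hat g|_{T\cI}=h,\qquad \pa_x\det(\hat g_{AB})|_{\cI}=0 .
$$
Capital indices refer to $\sph$. This is the Newman--Unti gauge. The level sets of $v$ are the ingoing null hypersurfaces from the spheres of $\cI$, the angles are constant on their generators, and $1/x$ is an affine parameter for $g$, whose origin is fixed by the last condition. We take $t=v+\tau(x)$, where
$$
\tau(0)=0,\quad \tau'(0)=1,\quad \tau'>0,\quad \tau'\Delta<2,\quad \tau\le\tfrac12\qquad\text{on }[0,2x_+].
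$$
Then $\Sigma_t$ is space-like and orthogonal to $\cI$.

We use three known facts about solutions of \eqref{eq:Ein} which are conformally smooth at $\cI$.
\begin{enumerate}
\item[(F1)] The Taylor coefficients of $\hat g$ at $\cI$ of order at most two are found by solving \eqref{eq:Ein} order by order, and are functions of the 2-jet of $h$ \cite{FG}. In particular $\hat g-\hat g_M=O(x^3)$ where $h=h_0$.
\item[(F2)] Split $K|_\cI$ into its electric and magnetic parts $K^{\rm e},K^{\rm m}$ with respect to the unit normal $n$ of $\cI$. Then $K^{\rm m}$ is a non-zero constant times the Cotton tensor of $h$ \cite[(3.6)]{Fr2}.
\item[(F3)] Conformally smooth Cauchy data on a slice orthogonal to $\cI$, together with a smooth conformal structure on $\cI$ satisfying the corner conditions, determine a conformally smooth solution for a short time, uniquely up to diffeomorphism; see \cite{Fr1} and \cite[Theorem 3.1]{Fr2}. By finite speed of propagation, this also applies when there is a space-like inner boundary.
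\end{enumerate}

We next define $\Gamma$. The tractor bundle of $\hat g$ is $\RR\oplus TX\oplus\RR$, where $X$ is the space-time. It has the metric $2a_0a_2+|a_1|^2$ and the metric connection
$$
\nabla^{\rm tr}(a_0,a_1,a_2)=\big(da_0-a_1^\flat,\ \nabla a_1+a_0\mathsf P+a_2\operatorname{Id},\ da_2-\mathsf P(a_1,\cdot)\big),
$$
where $\mathsf P$ is the Schouten tensor. The curvature of this connection consists of the Weyl and Cotton tensors \cite{BEG}. For $Z=(0,0,1)$ we have $\nabla^{\rm tr}Z=(0,\operatorname{Id},0)$. By \eqref{eq:Ein}, $\nabla^2x+x\mathsf P$ is pure trace, so $\mathsf P(\pa_x,\pa_x)=0$, and hence $(\nabla^{\rm tr}_{\pa_x})^2Z=0$.

Over $\cI$, identify the tractor bundle with that of $\hat g_M$, using an isometry of tangent spaces which matches $\pa_x$ and $n$ and depends smoothly on the value of $h$. Extend the identification by parallel transport along $\pa_x$. The connection is now given by a one-form $\Gamma$ on a fixed bundle, with $\Gamma(\pa_x)=0$. The section $Z$ is affine in $x$ and is the same for all metrics. The isometry $\nabla^{\rm tr}Z:TX\to Z^\perp/Z$ is our frame, and $K$ is regarded as a section of a fixed bundle by means of it.

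\begin{lemma}\label{lem:system}
The frame, the metric $\hat g$ and the Levi-Civita connection coefficients in the frame are smooth pointwise functions of $\Gamma$. Moreover
\begin{equation}\label{eq:system}
\pa_x\Gamma=\mathcal G(\Gamma)K,\qquad
\hat g^{\mu\nu}\pa_\mu\pa_\nu K=\mathcal Q(\Gamma,\pa\Gamma,K,\pa K),
\end{equation}
with $\mathcal G,\mathcal Q$ smooth up to $\cI$. On $\cI$,
\begin{equation}\label{eq:bc}
\Gamma=f_1,\qquad K^{\rm m}=f_2,\qquad nK^{\rm e}+f_3K^{\rm e}=f_4,
\end{equation}
where $f_1,f_3$ are functions of the 2-jet of $h$, and $f_2,f_4$ of its 3-jet and 4-jet.
\end{lemma}

\begin{proof}
The form $\nabla^{\rm tr}Z$ is algebraic in $\Gamma$. It determines the frame and the splitting of the tractor bundle. To compute $\nabla$ on a frame vector, lift the vector to the middle slot, apply $\nabla^{\rm tr}$, and project to the middle slot. The lift differs from a fixed section by a multiple of $Z$. The derivative of this multiple is removed by the projection, so no derivative of $\Gamma$ appears. The tensor $\mathsf P$ involves one derivative of $\Gamma$.

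Since $\Gamma(\pa_x)=0$, the derivative $\pa_x\Gamma$ is a component of the curvature. The Weyl tensor is $xK$, and the Cotton tensor is a contraction of $K$ with $\nabla x$ \cite{Fr1}. This gives the first equation. The Bianchi equation $\nabla^aK_{abcd}=0$ implies that $\nabla^a\nabla_aK$ is bilinear in $K$ and the Riemann tensor of $\hat g$, which gives the second.

The first two boundary conditions follow from (F1) and (F2). For the third, the Bianchi equation expresses $\nabla_nK^{\rm e}$ through the curl of $K^{\rm m}$ along $\cI$ and undifferentiated terms.
\end{proof}

Below, $d$ denotes a sufficiently large absolute constant.

\begin{prop}\label{prop:local}
Let $g$ be a smooth solution in null gauge on $\{t\le T,\ x\le x_1\}$, with boundary metric $h$, equal to a Schwarzschild--AdS metric in the distant past. Suppose that $\Sigma_t$ and $\{x=x_1\}$ are space-like.
\begin{enumerate}
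\item If $h'-h$ is supported in $v\ge-L$ and is sufficiently small in $H^d$, there is a unique solution $g'$ on the same region, with boundary metric $h'$, which equals $g$ in the past. For every $i$,
$$\sup_t\|\cU'-\cU\|_{i,t}\le C_i\|h'-h\|_{H^{i+d}}.$$
\item Let $g=g_M$ and $x_+<x_1\le3x_+$. Suppose a solution $g'$ satisfies $\|\cU'-\cU_M\|_{6,t_0}\le c\,(x_1-x_+)$. Then it continues, with boundary metric $h_0$, to $t\le t_0+2$, and
$$\|\cU'-\cU_M\|_{i,t}\le C_i\|\cU'-\cU_M\|_{i,t_0}\qquad (i\ge1).$$
The constants $c,C_i$ are independent of $t_0$ and $x_1$, and locally uniform in $M$.
\end{enumerate}
\end{prop}

\begin{proof}
Subtract the systems \eqref{eq:system}, \eqref{eq:bc} for $g'$ and $g$. Remove the boundary data by subtracting an extension, which costs a fixed number of derivatives of $h'-h$. Remove the Robin term by multiplying $K^{\rm e}$ by $e^{xf_3}$. What remains is a wave system with scalar principal part and Dirichlet or Neumann conditions, coupled to a transport equation. The transport field is transversal to $\Sigma_t$ and enters through $\cI$.

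The standard energy identities control both unknowns in $H^1(\Sigma_t)$, and the flux through $x=x_1$ has the favourable sign. For higher derivatives, use coordinates near $\cI$ in which $n$ is a coordinate field; these depend only on $h'$. Commute with tangential derivatives, and recover normal derivatives from the equations. Moser's inequalities and Gronwall's lemma give the stated bounds, as long as $\|\cU'-\cU\|_{6,t}$ is small enough for the hypersurfaces to stay space-like. The bound for $i=6$ keeps this norm small.

Thus a solution defined for $t<t_*$ has all its derivatives bounded, and extends smoothly to $\Sigma_{t_*}$. The corner conditions hold there, so (F3) continues it. The gauge continues as well, being defined by ordinary differential equations. Uniqueness follows from the estimate for differences.
\end{proof}

\begin{lemma}\label{lem:norms}
Suppose that $\|h-h_0\|_{H^{s+2}}\le1$, and that for $t\le T$ the norm $\|\cU-\cU_M\|_{6,t}$ is small and $N_s(t)\le1/\delta$. Then $\|\cU\|_{s,t}\le C_*$ for $t\le T$, where $C_*$ depends only on $M,s,\delta$.
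\end{lemma}

\begin{proof}
Each generator reaches $\Sigma_t$ from $\cI$ within time $1/2$. So the first equation of \eqref{eq:system} bounds $\sup_t\|\Gamma\|_{i,t}$ in terms of $\sup_t\|K\|_{i,t}$. The derivatives of $K$ of order $i+1$ are combinations of $\nabla^{i+1}K$ and of terms with at most $i$ derivatives on each factor. Now use induction on $i\ge6$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

In Sections~\ref{sec:energy}--\ref{sec:waves} we work on $0\le x\le x_+$ with the background $g_0=g_M$. All constants are locally uniform in $M$. A prime denotes $\pa_x$, and a dot or $D$ denotes $\pa_v$.

Let $\cE(g)$ be the Euler--Lagrange expression of the Einstein--Hilbert action for \eqref{eq:Ein}, identified with a covariant 2-tensor by means of $g_0$ and its volume form. Write
$$
\cE(g_0+k)=Pk+Q(k,k)+\cdots .
$$
The linearization of $\cE$ at \emph{any} metric is formally symmetric. Hence so are $P$ and $Q(u,\cdot)$, for every real $u$. Moreover $P\cL_\Xi g_0=0$ for every vector field $\Xi$, and $Pk$ is divergence free. We write $\langle F,k\rangle$ for the Hermitian pairing on a slice $v=\text{const}$, so that $\int\langle F,k\rangle\,dv$ is the space-time pairing.

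For a 2-tensor we say that $k=O(x^a)$ if $x^{2-a}k$ is smooth up to $\cI$. The operator $\cE$ is built from the vector fields $x\pa$; that is, it is a 0-differential operator as in \cite{Va}. So $P$ preserves this order, and $Q$ adds orders.

For $k=O(x^3)$, let $|k|_v$ be an $L^2$-Sobolev norm of $k/x$ on the slice, including $v$-derivatives, and let $\|k\|_t=\sup_{v\le t}|k|_v$. Let $|F|^\flat_v$ be a Sobolev norm on $\sph$, again including $v$-derivatives, of the following Taylor coefficients of $F$: those of order at most $x^5$ at $\cI$, and finitely many at $x_+$. \emph{In inequalities between these norms, the order on the right may exceed the order on the left by an absolute constant.} When $F=Pk$, we write $\equiv$ for equality modulo terms bounded by $|F|^\flat$.

If $k=O(x^3)$, integration from $\cI$ gives a vector field $\Xi$, with coefficients $O(x^4)$, such that $k_B=k-\cL_\Xi g_0$ is in \emph{Bondi gauge}:
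$$k_{xx}=0,\qquad k_{xA}=0,\qquad q^{AB}k_{AB}=0 .$$
The difference $k-k_B$ is bounded by these three components of $k$.

We decompose into spherical harmonics $Y$ of degree $j$, and put
$$
\lambda=j(j+1),\qquad \mu=\lambda-2,\qquad \kappa=6M/\mu,\qquad y=1+\kappa x .
$$
Let $Y_A$ be $dY$ for even parity, and $*dY$ for odd parity. Let $Y_{AB}$ be the trace-free symmetric derivative of $Y_A$. Its divergence is $-\frac\mu2Y_A$. In Bondi gauge,
$$
x^2k=(H\,dv^2-4\beta\,dv\,dx)Y-2U\,Y_A\,dv\,d\theta^A+G\,Y_{AB}\,d\theta^Ad\theta^B .
$$
Here $H=\beta=0$ for odd parity, and $G$ is absent for $j\le1$.

We use the linearized Bondi--Sachs equations \cite{MW,CC}, in the variable $x$. The component $F_{xx}$ of $F=Pk$ is a constant multiple of $\beta'Y/x$. Up to terms linear in $\beta$, the component $F_{xA}$, the trace-free part of $F_{AB}$, and $x^{-2}F_{xv}$ are non-zero absolute constants times $F_1Y_A$, $F_2Y_{AB}$ and $F_3Y$ respectively, where
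\begin{align*}
F_1&=x^2(U'/x^2)'-\tfrac\mu2G',\\
F_2&=-x(\dot G/x)'+\tfrac12x^2(\Delta G'/x^2)'-x^2(U/x^2)',\\
F_3&=(H/x^3)'-\tfrac{\lambda}{2x^2}\big(\tfrac\mu2G-x^4(U/x^4)'\big).
\end{align*}
For odd parity $F_3$ is absent. By the Bianchi identity, the remaining components of $F$ are determined by these, algebraically or by integration in $x$.

For $j\ge2$, the solutions of $F_1=0$ are
$$
(U,G)=\cK\Phi:=\big(\Phi-x\Phi',\ \tfrac2\mu(2\Phi'-x\Phi'')\big).
$$
For such $(U,G)$, a direct calculation gives $F_3=(H/x^3+\lambda\Phi/x^2)'$ and
\begin{equation}\label{eq:master}
(xF_2)'=-\frac{x^2}{\mu}(\cM\psi)',\qquad \psi=\Phi'',
\end{equation}
where
$$
\cM\psi=(\Delta\psi')'-2\dot\psi'-(\lambda-6Mx)\psi
$$
is the Regge--Wheeler operator. We note that
\begin{equation}\label{eq:xy}
\cM(a(v)\,y)=-(\lambda+2\kappa D)a,\qquad \cM x=-\mu x .
\end{equation}

For even parity, the Bondi gauge is preserved by the vector fields
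\begin{equation}\label{eq:Xi}
\Xi=\xi_1Y\pa_v+(\xi_0+x\xi_1)\big(Y^A\pa_A-\tfrac\lambda2xY\pa_x\big),\qquad \xi_i=\xi_i(v).
\end{equation}
The tensor $\cL_\Xi g_0$ has $G=2(\xi_0+x\xi_1)$ and $2\beta=\dot\xi_1+\lambda\xi_0/2$. If $\xi_0=-2\dot\xi_1/\lambda$, then $\beta=0$, and $\cL_\Xi g_0$ is given by $(U,G)=\cK\Phi_\Xi$ and $H=-\lambda x\Phi_\Xi-\frac12x^3\cM\Phi_\Xi''$, with
\begin{equation}\label{eq:PhiXi}
\Phi_\Xi=\Big(\frac{1+2D^2/\lambda}{\mu}-\frac{xD}{\lambda}+\frac{x^2}2+\frac{\kappa x^3}6\Big)\mu\xi_1 .
\end{equation}
For odd parity the corresponding field is $\xi_0Y^A\pa_A$, which gives $G=2\xi_0$.

We also need the conservation laws on $\cI$. If $k=O(x^3)$, pass to the Fefferman--Graham gauge near $\cI$, and let $\cT/3$ be the coefficient of $x^3$ in $x^2k$. The trace and the divergence of $\cT$ are combinations of the Taylor coefficients of $F$ of orders $x^3$ and $x^4$ \cite{FG}. The change of gauge alters the tangential coefficient of $x^3$ only by a multiple of $h_0$. So, with a subscript $3$ denoting coefficients of $x^3$ and with $\mathsf e=2H_3$,
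$$
\cT_{vv}\equiv\mathsf eY,\qquad \cT_{vA}\equiv-3U_3Y_A,\qquad \cT_{AB}\equiv3G_3Y_{AB}+\tfrac12\mathsf eYq_{AB}.
$$
The divergence condition becomes
\begin{equation}\label{eq:laws}
\dot{\mathsf e}\equiv3\lambda U_3,\qquad 6\dot U_3\equiv3\mu G_3-\mathsf e .
\end{equation}
For odd parity $\mathsf e=0$ and the first relation is absent. For $j=0$ the second is absent.

\emph{For the rest of this section, $k=O(x^3)$ is rapidly decreasing as $v\to-\infty$, and $F=Pk$.}

\begin{lemma}\label{lem:low}
If $k$ has degree $j\le1$, then $|k_B|_t\le C\big(\|F\|_t+\int_{-\infty}^t|F|^\flat\,dv\big)$.
\end{lemma}

\begin{proof}
The equations for $F_{xx}$, $F_1$ and $F_3$ determine $\beta$, $U$ and $H$ from $F$, $U_3$ and $\mathsf e$ by integration in $x$. The system \eqref{eq:laws} reduces to $\dot{\mathsf e}\equiv0$, to $\dot U_3\equiv0$, or to a harmonic oscillator. In each case its propagator is bounded.
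\end{proof}

For $j\ge2$ define the boundary operator
$$
\cB\phi=\phi(0)\quad\text{(odd)},\qquad
\cB\phi=\phi'(0)-\big(D+\kappa+\tfrac{2\kappa}\lambda D^2\big)\phi(0)\quad\text{(even)}.
$$
Substituting $\phi=y\cdot(\phi/y)$ and using \eqref{eq:xy}, we get the Hardy identity
\begin{multline}\label{eq:Hardy}
\int_0^{x_+}\big(\Delta|\phi'|^2+(\lambda-6Mx)|\phi|^2\big)dx+\kappa|\phi(0)|^2\\
=\int_0^{x_+}\Big(\Delta y^2|(\phi/y)'|^2+\frac\lambda y|\phi|^2\Big)dx .
\end{multline}

The next proposition bounds a master field by the pairing of $F$ with $\dot k$. It is important that the other terms are small when $F$ is small and vanishes near both ends of the interval.

\begin{prop}\label{prop:energy}
Suppose $k$ contains only degrees $j\ge2$. There is a scalar field $\phi$, with one component for each harmonic and parity, which depends linearly on $k$, commutes with time translations, and satisfies $\|\phi\|_t\le C\|k\|_t$. For odd parity $\phi(0)=0$. Moreover
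\begin{equation}\label{eq:recon}
|k_B|_v\le C(|\phi|_v+|F|_v),\qquad |\cM\phi|_v+|\cB\phi|_v\le C|F|_v,
\end{equation}
and
\begin{multline}\label{eq:energy}
\|\phi(t)\|^2_{L^2}\le C\Big|\re\int_{-\infty}^t\langle F,\dot k\rangle\,dv\Big|\\
+C\|k\|_t\Big(\|F\|_t+\int_{-\infty}^t|F|^\flat\,dv\Big)+C\int_{-\infty}^t|F|^2\,dv .
\end{multline}
\end{prop}

\begin{proof}
Call an error \emph{admissible} if it is bounded by the second line of \eqref{eq:energy}. Since $F$ is divergence free, its pairing with a Lie derivative of $g_0$ consists of boundary terms. So replacing $k$ by $k_B$ causes an admissible error, and we assume that $k=k_B$.

We first reduce to the case $F_{xx}=F_{xA}=0$. Let $k^{(1)}$ have the same $\beta$ as $k$, have $U=H=0$, and have $G$ determined by $(Pk^{(1)})_{xA}=F_{xA}$ and $G(0)=0$. Then $k^{(1)}=O(x^3)$, and it is bounded by $F$. Let $\Xi$ be \eqref{eq:Xi} with $\xi_1=0$ and $\lambda\xi_0=4\beta(x_+)$; for odd parity let $\Xi=0$.

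The tensor $k^{(1)}-\cL_\Xi g_0$ has $\beta\equiv0$ and $F_1\equiv0$ at the level of jets at $x_+$. Its jet there is therefore $\equiv$ to that of some $(\cK\Phi_1,H_1)$, with $\Phi_1,H_1$ bounded by $F$. Let $\zeta$ be a cutoff equal to $1$ near $x_+$ and to $0$ near $\cI$, and put
$$k_1=k^{(1)}-(\cK(\zeta\Phi_1),\zeta H_1),\qquad k_2=k_1-\cL_{\zeta\Xi}g_0 .$$
Both are bounded by $F$, and the jet of $k_2$ at $x_+$ is $\equiv0$.

Now $Pk_1=Pk_2$ has the same $xx$ and $xA$ components as $F$. Its Taylor coefficients at $x_+$, and at $\cI$ through order $x^4$, are $\equiv0$; we use no others below. Replacing $k$ by $k-k_1$ changes the pairing by the time integrals of $\langle F,\dot k_1\rangle$ and $\langle Pk_2,\dot k-\dot k_1\rangle$. The first is admissible. So is the second, after $P$ is moved to the other side by Green's formula.

We may thus assume that $\beta=0$ and $(U,G)=\cK\Phi$, with $\Phi=O(x^3)$. Put $\psi=\Phi''$ and
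$$S=\cM\psi-(\cM\psi)(x_+).$$
Since $F_2=O(x^2)$, equation \eqref{eq:master} shows that $S$ is bounded by $F$. Integration by parts in \eqref{eq:master} gives
\begin{equation}\label{eq:moments}
S(0)\equiv2\mu\int\frac{F_2}{x^2}\,dx,\qquad \int yS\,dx\equiv\mu\int\frac{F_2}{x}\,dx .
\end{equation}
Only $F_2$ contributes to the pairing. Using $G/x^3=-\frac2\mu(\Phi'/x^2)'$ and \eqref{eq:master} again, we find, for normalized $Y$,
\begin{equation}\label{eq:pairing}
\langle F,\dot k\rangle=c_0\lambda\mu\int F_2\,\dot{\bar G}\,\frac{dx}{x^2}
=\frac{2c_0\lambda}{\mu}\int S\,\dot{\bar\psi}\,dx+O(|F|^\flat|k|).
\end{equation}
Here $c_0\ne0$ is the same constant for all $j$ and both parities. In terms of $\psi$, the laws \eqref{eq:laws} read
\begin{equation}\label{eq:laws2}
(\cM\psi)(0)\equiv-\mathsf e,\qquad \dot{\mathsf e}\equiv-\lambda\psi'(0).
\end{equation}

Suppose the parity is odd, and put $\phi=\psi$. Pair $F$ with the Lie derivative of $g_0$ along $\xi_0Y^A\pa_A$, for an arbitrary test function $\xi_0$. This gives $\int F_2x^{-2}dx\equiv0$, so $S(0)\equiv0$. Since $\mathsf e=0$, it follows that $\cM\phi\equiv S$.

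Suppose the parity is even. Pair $F$ with $\cL_\Xi g_0$, where $\xi_1$ is a test function and $\xi_0=-2\dot\xi_1/\lambda$. This gives
$$\int F_2x^{-1}dx+\tfrac2\lambda D\int F_2x^{-2}dx\equiv0 .$$
By \eqref{eq:moments}, $\int yS\,dx\equiv-\dot S(0)/\lambda$. Let $a$ be the solution of $(\lambda+2\kappa D)a=-(\cM\psi)(x_+)$ which decays in the past, and put $\phi=\psi-ay$. Then $\cM\phi=S$ and $\phi(0)=-a$. By \eqref{eq:laws2},
$$\lambda\psi'(0)\equiv\dot S(0)-D(\lambda+2\kappa D)a .$$
Hence $\cB\phi\equiv\dot S(0)/\lambda\equiv-\int yS\,dx$.

In both cases $\phi$ determines $\psi$ and $\Phi$, and then $H$ is recovered from $F_3$ and \eqref{eq:laws2}. This proves \eqref{eq:recon}. Also, in both cases,
$$
\int S\,\dot{\bar\psi}\,dx=\int(\cM\phi)\,\dot{\bar\phi}\,dx+(\cB\phi)\,\dot{\bar\phi}(0)+O(|F|^\flat|k|).
$$
The real part of the first two terms on the right is $-\frac12\dot{\mathsf E}-|\dot\phi(x_+)|^2$, where $\mathsf E$ is the expression \eqref{eq:Hardy} plus $\frac{2\kappa}\lambda|\dot\phi(0)|^2$. Since $\mathsf E\ge c\|\phi\|^2_{L^2}$, integrating \eqref{eq:pairing} in $v$ and summing over the harmonics proves \eqref{eq:energy}.
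\end{proof}

\section{Non-resonant frequencies}\label{sec:nonres}

We now take the time dependence $e^{-i\sigma v}$, with $\sigma$ real. Let $z=\int_0^x\Delta^{-1}dx$ and $R=e^{i\sigma z}\phi$. Then
$$
\Delta e^{i\sigma z}\cM\phi=R_{zz}+(\sigma^2-V)R,\qquad V=\Delta(\lambda-6Mx).
$$
For even parity, $\cB\phi=R_z(0)-(\kappa-2\kappa\sigma^2/\lambda)R(0)$.

Let $x_a=1/(6M)$. The \emph{model problem} is $\cM\phi=0$, $\cB\phi=0$ on $[0,x_a]$, with a Dirichlet condition at $x_a$. It is the self-adjoint eigenvalue problem for the quadratic form
$$\int(|R_z|^2+V|R|^2)\,dz+\kappa|R(0)|^2$$
relative to the norm squared $\int|R|^2dz+\frac{2\kappa}\lambda|R(0)|^2$. Let $\sigma_0<\sigma_1<\cdots$ be its positive eigenfrequencies.

\begin{lemma}\label{lem:spec}
For large $j$ and $0\le n\le j^{1/20}$,
$$
\sigma_n=j+1+2n+O(j^{-1/4})\ \ \text{(even)},\qquad \sigma_n=j+2+2n+O(j^{-1/4})\ \ \text{(odd)}.
$$
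The even ground state, normalized by $R(0)=1$, satisfies
\begin{equation}\label{eq:symbol}
|\pa_z^iR|\le C_{iN}\,j^{i/2}(1+j^{1/2}z)^{-N}\quad\text{for all }i,N .
\end{equation}
\end{lemma}

\begin{proof}
On $[0,x_a]$ we have $V=\lambda(1+z^2)+O(\lambda z^3+1)$ and $V\ge\lambda+c\lambda z^2-C$. Also $\kappa=O(j^{-2})$. Rescale $z$ by $j^{-1/2}$ and use the min-max principle to compare with the harmonic oscillator on a half-line, with the Neumann condition for even parity and the Dirichlet condition for odd parity. This gives
$$\sigma_n^2=\lambda+\lambda^{1/2}(4n+1)+O(j^{1/2}(1+n)^{3/2})$$
in the even case, and the same with $4n+3$ in the odd case. The rescaled even ground state converges to a Gaussian. Agmon's estimate and the equation then give \eqref{eq:symbol}.
\end{proof}

Fix a large $j_0$. We call a real frequency $\sigma$ \emph{non-resonant}, for a given degree $j\ge2$ and a given parity, if
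$$
|\sigma|\le j+\tfrac34,\qquad\text{or the parity is even, }j\ge j_0\text{ and }\big||\sigma|-j-2\big|\le\tfrac12 .
$$

\begin{prop}\label{prop:nonres}
Suppose $k=O(x^3)$ is Schwartz in $v$ and contains only non-resonant frequencies. Then the field of Proposition~\ref{prop:energy} satisfies
$$\int\|\phi\|_{L^2}^2\,dv\le C\Big(\int|Pk|^2dv\Big)^{1/2}\Big(\int|k|^2dv\Big)^{1/2}.$$
\end{prop}

\begin{proof}
Let $\mathsf f=\|\cM\phi\|_{C^1}+|\cB\phi|$ and $\mathsf S=\mathsf f\,(\mathsf f+\|\phi\|_{C^1})$. By Plancherel's theorem and \eqref{eq:recon}, it suffices to prove that $\|\phi\|_{L^2}^2\le Cj^C\mathsf S$ at each non-resonant frequency. We use the flux identity
\begin{equation}\label{eq:flux}
\sigma|\phi(x_+)|^2=\im\Big(\int\bar\phi\,\cM\phi\,dx+\bar\phi(0)\,\cB\phi\Big).
\end{equation}

Let $j\ge j_0$. Near $I=[x_a/2,5/(12M)]$ we have $\Delta\ge1+c$, so $V-\sigma^2\ge cj^2$. Agmon's estimate gives
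$$
\|R\|^2_{H^1(I)}\le C\big(j^{-10}\|\phi\|^2_{L^2}+\mathsf f^2\big).
$$
Cut $R$ off inside $[x_a/2,x_a]$. By Lemma~\ref{lem:spec}, the distance from $\sigma^2$ to the spectrum of the model problem is at least $cj$. So $\|\phi\|^2_{L^2(0,x_a/2)}$ is bounded by $C\|R\|^2_{H^1(I)}+Cj^C\mathsf f^2$.

Next let $\chi$ rise from $0$ to $1$ inside $[3/(8M),5/(12M)]$. On its support $-V_z\ge cj^2\Delta$. Integrate the identity
\begin{multline*}
\big(\chi(|R_z|^2+(\sigma^2-V)|R|^2)\big)_z
=\chi_z\big(|R_z|^2+(\sigma^2-V)|R|^2\big)\\
-\chi V_z|R|^2+2\chi\Delta\re(e^{i\sigma z}\cM\phi\,\bar R_z).
\end{multline*}
The boundary term at the horizon is $2\sigma^2|\phi(x_+)|^2$, and it is controlled by \eqref{eq:flux}. Since $\Delta\,dz=dx$, we get
$$\int\chi|\phi|^2dx\le C\|R\|^2_{H^1(I)}+Cj^C\mathsf S .$$
Adding the three estimates and absorbing the term $j^{-10}\|\phi\|^2_{L^2}$ proves the claim for $j\ge j_0$.

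For bounded $j$ and $\sigma$, we claim that $\sup|\phi|\le C\mathsf f$. Integrating the equation for $\Delta e^{2i\sigma z}\phi'$ from $x_+$ gives
\begin{equation}\label{eq:volterra}
|\phi'(x)|\le C\sup_{[x,x_+]}(|\phi|+|\cM\phi|).
\end{equation}
If the claim failed, compactness would therefore give a non-zero Lipschitz solution of $\cM\phi=0$, $\cB\phi=0$. If $\sigma\neq0$, then $\phi(x_+)=0$ by \eqref{eq:flux}, and $\phi=0$ by \eqref{eq:volterra}. If $\sigma=0$, then $\phi=0$ by \eqref{eq:Hardy}. Either case is a contradiction.
\end{proof}

\section{Trapped waves}\label{sec:waves}

Let $(\vartheta,\alpha)$ be polar coordinates on $\sph$. In this section $j$ is large, the parity is even, and $Y=\sin^j\vartheta\,e^{ij\alpha}$. Let $\omega=\sigma_0$ be the lowest frequency of the model problem. It is continuous in $M$, and $\omega=j+1+O(j^{-1/4})$. All fields constructed here have derivatives of order $i$ bounded by $C_ij^{C+i}$.

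\begin{lemma}\label{lem:waves}
There are tensors $u,u_B=O(x^3)$ and a vector field $\Theta$, with angular dependence determined by $Y$ and time dependence $e^{-i\omega v}$, such that:
\begin{enumerate}
\item $u$ is supported in $x\le x_a$, and $Pu=O(j^{-\infty})$;
\item $u_B=u+\cL_\Theta g_0$ is in Bondi gauge with $\beta=0$, and $\Theta=0$ near $\cI$.
\end{enumerate}
Moreover, for every $N$ there are an $L$ independent of $j$, and a tensor $u^f$ in Bondi gauge with $\beta=0$, such that:
\begin{enumerate}
\setcounter{enumi}{2}
\item $u^f=0$ for $v\le-L$, and $Pu^f=O(j^{-\infty})$;
\item $x^2u^f$ is smooth up to $\cI$, and its boundary value is supported in $v\le-1$ and has no $dv^2$ component;
\item for $v\ge-1$, the derivatives of order $i$ of $x^2(u^f-u_B)$ are $O(j^{i-N})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\phi(v,x)$ is supported in $x<x_a$, is bounded in $v$, and satisfies
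$$
\cM\phi=O(j^{-\infty}),\qquad \cB\phi=(\lambda-2\kappa D)\chi+O(j^{-\infty})
$$
for a compactly supported $\chi(v)$. Let $\Phi''=\phi$, with $\Phi=0$ for $x\ge x_a$. Let $k^0$ have $\beta=0$, $(U,G)=\cK\Phi$ and $H=-\lambda x\Phi$. Then $F_1=F_3=0$. Integrating \eqref{eq:master} and the Bianchi identity from $x_a$ gives $Pk^0=O(j^{-\infty})$. This holds up to $\cI$, because the derivatives of $x^2Pk^0$ are polynomially bounded.

We have $\Phi(0)=\int x\phi\,dx$ and $\Phi'(0)=-\int\phi\,dx$. Integrate $\cM\phi$ against $x$ and against $y$, using \eqref{eq:xy}. Modulo $O(j^{-\infty})$ this gives
$$
\mu\Phi(0)=\phi(0)-2D\Phi'(0),\qquad (\lambda-2\kappa D)\big(\Phi'(0)+\dot\phi(0)/\lambda\big)=\cB\phi .
$$
The operator $\lambda-2\kappa D$ is invertible on bounded functions, so $\Phi'(0)+\dot\phi(0)/\lambda=\chi$.

Take $\Xi$ as in \eqref{eq:PhiXi}, with $\mu\xi_1=\phi(0)$. Then, again modulo $O(j^{-\infty})$,
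$$
\Phi-\Phi_\Xi=-2\dot\chi/\mu+x\chi+O(x^3).
$$
So $k^0-\cL_\Xi g_0$ has boundary values $U=-2\dot\chi/\mu$, $G=4\chi/\mu$ and $H=0$, and it is $O(x^3)$ outside the support of $\chi$. We subtract the $O(j^{-\infty})$ Taylor coefficients of order at most two, cut off near $\cI$, so that these statements become exact.

First take $\chi=0$ and $\phi=e^{-i\omega(v+z)}R$, where $R$ is the ground state, cut off inside $[x_a/2,x_a]$. With $\zeta$ equal to $1$ near $\cI$ and supported in $x<x_a$, put
$$
u_B=k^0-\cL_\Xi g_0,\qquad u=k^0-\cL_{\zeta\Xi}g_0,\qquad \Theta=(\zeta-1)\Xi .
$$
This gives (i) and (ii).

Next take $\chi=c\,e^{-i\omega v}\chi_0(v)$. Here $\chi_0$ is the convolution of a bump function with $N'$ copies of $1_{[0,\pi]}$, normalized to have integral $1$, and translated to have support in $v\le-1$. Solve the time-dependent model problem with $\cB\phi=(\lambda-2\kappa D)\chi$ and with $\phi=0$ in the past. The transform of $\chi$ is rapidly decreasing in $|\sigma-\omega|$. Hence Agmon's estimate, applied to the Laplace transform for bounded times and to the eigenfunctions for later times, shows that $\phi=O(j^{-\infty})$ for $x\ge x_a/2$. So $\phi$ can be cut off as before.

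By Duhamel's formula, for $v\ge-1$ the solution is a sum of eigenmodes. The coefficient at the frequency $\pm\sigma_n$ is $c\,\hat\chi_0(\pm\sigma_n-\omega)$ times a polynomially bounded factor. For the frequency $\omega$ this factor is at least $j^{-C}$ in modulus, and we choose $c$ to make the coefficient equal to $1$.

The transform of $1_{[0,\pi]}$ vanishes at the non-zero even integers. So by Lemma~\ref{lem:spec}, $\hat\chi_0(\sigma_n-\omega)=O(j^{-N'/4})$ for $1\le n\le j^{1/20}$. All remaining modes together contribute $O(j^{-\infty})$. For large $N'$, the tensor $u^f=k^0-\cL_\Xi g_0$ satisfies (iii)--(v).
\end{proof}

We need the effect of $u$ on light rays. Consider an equatorial null geodesic $\gamma$ of $\hat g_0$ which leaves $\cI$ at $(v,\alpha)$ with tangential covector $-E\,dv+J\,d\alpha$. Put $b=J/E$. If
$$b_c<b<1,\qquad b_c=(1+1/(27M^2))^{-1/2},$$
then $\gamma$ turns at the first root $x_b<1/(3M)$ of $b^2\Delta=1$. It returns to $\cI$ transversally, at $(v+T_b,\alpha+A_b)$, where
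\begin{equation}\label{eq:TA}
T_b=2\int_0^{x_b}\frac{dx}{\Delta\sqrt{1-b^2\Delta}},\qquad A_b=2\int_0^{x_b}\frac{b\,dx}{\sqrt{1-b^2\Delta}} .
\end{equation}

\begin{lemma}\label{lem:Xray}
For $b$ in a compact subset of $(b_c,1)$,
$$\int_\gamma(x^2u_B)(\dot\gamma,\dot\gamma)=E\,X_j(b)\,e^{-i(\omega v-j\alpha)},$$
where $X_j$ and its derivatives are polynomially bounded in $j$, and
$$
X_j(b)=-\frac{2(1-b^2)^{3/2}}{(1-b)^2j^2}\Big(1+e^{-i(\omega T_b-jA_b)}+O(j^{-1/2})\Big).
$$
\end{lemma}

\begin{proof}
Take $E=1$. The integral of a Lie derivative $x^2\cL_\Xi g_0$ is the difference of the values of $2\hat g_0(\Xi,\dot\gamma)$ at the endpoints. It remains to integrate $k^0$. By \eqref{eq:symbol} this is concentrated in $x=O(j^{-1/2})$, where the phase is non-stationary along $\gamma$. Integration by parts gives one contribution from each endpoint. With relative error $O(j^{-1/2})$, we may compute these using
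$$
\Phi=-j^{-2}\phi,\quad \Phi'=ij^{-1}\phi,\quad \lambda=\mu=j^2,\quad Y_\alpha=ijY,\quad Y_{\alpha\alpha}=-\tfrac12j^2Y,
$$
and the tangent $(\dot v,\dot x,\dot\alpha)=(1-n,n,b)$. Here $n=(1-b^2)^{1/2}$ at the initial point.

After division by $e^{-i(\omega v-j\alpha)}$, the integrand at parameter $\varsigma\geq0$ is then
$$
\big(n\varsigma(1-n-b)^2+2ij^{-1}b(1-n-b)\big)e^{-ij(1-b)\varsigma}.
$$
The term $-\cL_\Xi g_0$ contributes $2\hat g_0(\Xi,\dot\gamma)=-2(1+2b)j^{-2}$ at this endpoint. The total is $j^{-2}$ times
$$
-\frac{n(1-n-b)^2}{(1-b)^2}+\frac{2b(1-n-b)}{1-b}-2(1+2b)=-\frac{2n^3}{(1-b)^2}.
$$
At the final point both $n$ and the overall sign are reversed, so the coefficient is the same.
\end{proof}

\section{Long time estimates}\label{sec:long}

We now fix the notation for the rest of the paper. The background is $g_0=g_{M'}$, with $M'$ close to $M$; the quantities $\Delta$, $x_+$, $x_a$ and $\cU_0$ refer to it. Let $\ell$ be a large integer, and put
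$$
\rho=\ell^{-N_0},\qquad \ep=\ell^{-s-C_0},\qquad T=\ell/\ep,\qquad x_1=x_++\ep^{1/2}.
$$
We write $a\lesssim b$ if $a\le\ell^Cb$, where $C$ is an absolute constant. In particular $C$ is independent of $N_0$, $C_0$ and $s$. The constants $N_0$ and $C_0$ are large and absolute, and $s_0$ is large compared with them, so that $\ep\le\rho^2$. Finally, $\ell$ is large depending on all other parameters, including $M$ and $\delta$. Constants independent of $\ell$ are thus absorbed in $\lesssim$.

Let $u_1,u_2$ be the waves of Lemma~\ref{lem:waves} of degrees $j_1=\ell$ and $j_2=2\ell$, with frequencies $\omega_1,\omega_2$. Take $N=N_0$ in that lemma. For complex numbers $|c_i|\lesssim\ep$, to be chosen in the next section, put
$$u=\re(c_1u_1+c_2u_2),$$
and define $u_B$, $\Theta$ and $u^f$ in the same way. Let $h$ be $h_0$ plus the boundary value of $x^2u^f$, with the $dv^2$ component corrected by a quadratic term so that $h^{-1}(dv,dv)=-1$. Then $h=h_0$ outside $-L\le v\le-1$.

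Let $g$ be the solution with boundary metric $h$ which equals $g_0$ in the past. By Proposition~\ref{prop:local}(i), it exists on $\{t\le4,\ x\le2x_+(M)\}$, and there
\begin{equation}\label{eq:early}
\|\cU-\cU_0\|_{i,t}\lesssim\ep\,\ell^i .
\end{equation}
We choose $C_0$ so that this bound tends to $0$ for $i=s$. By uniqueness, $g$ is invariant under reflection in the equator.

\begin{prop}\label{prop:long}
Suppose $4\le T_*\le T$, and $g$ exists on $\{t\le T_*,\ x\le x_1\}$ with $\|\cU\|_{s,t}\le C_*$, where $C_*$ is independent of $\ell$. Then
$$
|g-g_0-u_B|_v\lesssim\ep\rho\qquad\text{for }0\le v\le T_*-1 .
$$
\end{prop}

\begin{proof}
We first dispose of the loss of derivatives. Every function $f$ below is obtained from $g$ and the waves by a bounded number of operations, each of which loses a bounded number of derivatives. So on a time slab of unit length, $\|f\|_{H^{s-C}}\lesssim1$. Interpolation at the frequency $\ell^4$ gives, for bounded $i$,
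\begin{equation}\label{eq:interp}
\|f\|_{H^i}\lesssim\ell^{4i}\|f\|_{L^2}+\ell^{-4(s-C-i)}\lesssim\|f\|_{L^2}+\ep^3 .
\end{equation}
Thus all norms of bounded order are equivalent modulo $\ep^3$, and we no longer distinguish them. In particular, Lemma~\ref{lem:low} and Proposition~\ref{prop:energy} give the crude estimate
\begin{equation}\label{eq:crude}
\|k\|_t\lesssim\|Pk\|_t+\int_{-\infty}^t|Pk|\,dv+\|k-k_B\|_t+\ep^3 .
\end{equation}

The null gauge agrees with the Bondi gauge except for the trace condition. The equation $\operatorname{Ric}_{xx}=0$ expresses $\pa_x^2\log\det(\hat g_{AB})$ as a quadratic form in $\pa_x\hat g_{AB}$. Hence, as long as $g-g_0$ has size $\lesssim\ep$, the trace $q^{AB}(\hat g-\hat g_0)_{AB}$ has size $\lesssim\ep^2$.

Consider first $v\le3$. By (F1) and its linearization, the Taylor coefficients of $x^2(g-g_0-u^f)$ of order at most two are $\lesssim\ep^2$. Subtract them, and apply \eqref{eq:crude} together with \eqref{eq:early}. It follows that $g-g_0-u^f$ has size $\lesssim\ep^2$. By Lemma~\ref{lem:waves}(v), the assertion holds for $0\le v\le3$.

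For $3\le T'\le T_*-1$, put
$$\fm=\ep\rho+\sup_{0\le v\le T'}|g-g_0-u_B|_v .$$
We assume that $\fm\le\ep\rho^{1/2}$, and prove that $\fm\lesssim\ep\rho$. For large $N_0$ this improves the assumption, and the proposition follows by continuity in $T'$. Put
$$\fr=\ep\rho+\rho^{1/2}\fm .$$

\emph{The equation for the remainder.} We pass to the gauge in which the waves are localized. Let
$$
\tilde g=g-\cL_\Theta g+\tfrac12\cL_\Theta^2g,\qquad w=\tilde g-g_0-u .
$$
By covariance, $|\cE(\tilde g)|\lesssim\ep^3$. Also $w=O(x^3)$, and $w$ differs from $g-g_0-u_B$ by a term $\lesssim\ep^2$. Hence $|w|\lesssim\fm$ and $|w-w_B|\lesssim\ep^2$. With $Q_u=2Q(u,\cdot)$,
\begin{equation}\label{eq:w}
Pw=-Q(u,u)-Q_uw+R_0,\qquad |R_0|\lesssim\fm^2+\ep^3 .
\end{equation}
Note that $T|R_0|\lesssim\fr$. The first two terms on the right are $O(x^6)$ and supported in $x\le x_a$, so \emph{their $\flat$-norms vanish}.

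Let $\chi(v)$ be supported in $[0,T']$ and equal to $1$ on $[1,T'-1]$, and put $W=\chi w$. The commutator $[P,\chi]w$ has size $\lesssim\ep\rho$ on $[0,1]$, has size $\lesssim\fm$ on $[T'-1,T']$, and vanishes elsewhere.

\emph{Frequency decomposition.} For each degree $j\ge2$ and each parity, choose a smooth function $0\le\pi(\sigma)\le1$, with derivatives bounded uniformly in $j$, such that:
\begin{itemize}
\item $\pi=0$ for $\sigma\le j+\frac58$;
\item $\pi=0$ for $|\sigma-j-2|\le\frac14$, if the parity is even and $j\ge j_0$;
\item $\pi=1$ at every positive frequency which is not non-resonant.
\end{itemize}
For $j\le1$ let $\pi=0$. Write
$$W=W_++W_-+W_0+W_1 .$$
Here $W_\pm=\pi(\pm\sigma)^2W$, the term $W_1$ is the part of degree at most one, and $W_0$ contains only non-resonant frequencies. Let $\Pi=\sigma^{-1/2}\pi(\sigma)$. These multipliers commute with $P$ and with $k\mapsto k_B$. After a fixed loss of derivatives, their kernels decrease rapidly in time, uniformly in $j$.

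We claim that
\begin{equation}\label{eq:kin}
\Pi\,Q(u,u)=0,\qquad \Pi\,Q_uW_-=0 .
\end{equation}
Since $u_i$ and $u_{i'}$ are highest weight vectors, so is $Q(u_i,u_{i'})$. It has degree $j=j_i+j_{i'}$. Its sign under the antipodal map is $(-1)^j$, so its parity is even. Its frequency is $j+2+o(1)$, where $\pi$ vanishes. The term $Q(u_i,\bar u_{i'})$ has azimuthal number $m=j_i-j_{i'}$ and frequency $m+o(1)$, and it contains only degrees $j\ge|m|$. So $\pi$ vanishes there too. The remaining terms have negative frequency. This proves the first identity.

For the second, $Q_u$ shifts the pair $(\sigma,m)$ by $\pm(\omega_i,j_i)$. Passing from $\sigma\le-|m|-\frac58$ to $\sigma'\ge|m'|+\frac58$ would require $\omega_i\ge j_i+\frac54$, which is false.

\emph{The parts $W_1$ and $W_0$.} By Lemma~\ref{lem:low} and \eqref{eq:w},
\begin{equation}\label{eq:W1}
|W_1|_v\lesssim\fr\qquad\text{for }v\le T'-1 .
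\end{equation}
Away from the two end intervals, $|PW|\lesssim\ep^2$. Proposition~\ref{prop:nonres} could be applied directly to $W_0$, but the end intervals are short and should be counted separately. Its proof bounds $\|\phi\|^2_{L^2}$ by a product of the source and the solution at each frequency. We therefore first record the linear form of that bound which \eqref{eq:interp} provides. Apply \eqref{eq:interp}, summed over unit slabs, to the factor $(\int|W_0|^2dv)^{1/2}$ in Proposition~\ref{prop:nonres}, use \eqref{eq:recon}, and absorb. This gives
\begin{equation}\label{eq:W0}
\int|W_0|^2dv\lesssim\int|PW|^2dv+T\ep^4\lesssim\fm^2+T\ep^4\lesssim\fm^2 .
\end{equation}
The term $T\ep^4$ also accounts for $W-W_B$. Thus $W_0$ is small on average over the long interval.

\emph{The resonant part.} Let $t\le T'-\ep^{-1/2}$. We apply \eqref{eq:energy} to $k=\Pi W$. By \eqref{eq:w} and \eqref{eq:kin},
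$$
Pk=-\Pi Q_uW+R_1,\qquad \|R_1\|_t+\int_{-\infty}^t|R_1|\,dv\lesssim\fr .
$$
Indeed, $\Pi(\chi Q(u,u))$ has size $\lesssim\ep^2$ and decreases rapidly away from the ends of $[0,T']$. The commutator near $T'$ contributes an arbitrarily high power of $\ep$.

The term $\Pi Q_uW$ has size $\lesssim\ep\fm$, decreases rapidly for $v<0$, and has vanishing $\flat$-norm. So the second line of \eqref{eq:energy} is $\lesssim\fr\fm$. The same is true of the contribution of $R_1$ to the pairing.

In the rest of the pairing we insert the decomposition of $W$. The part $W_-$ contributes nothing, by \eqref{eq:kin}. The part $W_1$ contributes $\lesssim T\ep\,\fr\fm\lesssim\fr\fm$, by \eqref{eq:W1}. The part $W_0$ contributes $\lesssim\ep T^{1/2}\fm^2\lesssim\fr\fm$, by \eqref{eq:W0}.

For $W_+$, move $\Pi$ to the other side of the pairing. Commuting it with the cutoff at time $t$ costs $\lesssim\ep\fm^2$. Since $\pa_v\Pi^2W=-iW_+$, what remains is, up to sign,
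$$
\im\int_{-\infty}^t\langle Q_uW_+,W_+\rangle\,dv .
$$
The operator $Q_u$ is formally symmetric, and its coefficients vanish near $x_+$. The boundary term at $\cI$ vanishes because $u$ and $W_+$ are $O(x^3)$. So this expression equals a boundary term at $v=t$, and it is $\lesssim\ep\fm^2$. This cancellation is the conservation of wave action.

It follows from \eqref{eq:energy} and \eqref{eq:recon} that $|\Pi W|_t\lesssim(\fr\fm)^{1/2}$. Now $W_+=\sigma^{1/2}\pi(\sigma)\Pi W$, and $W_-$ is the complex conjugate of $W_+$. Therefore
\begin{equation}\label{eq:Wpm}
|W_\pm|_v\lesssim(\fr\fm)^{1/2}\qquad\text{for }v\le T'-2\ep^{-1/2}.
\end{equation}

\emph{Conclusion.} By \eqref{eq:W0}, every interval of length $\ep^{-1/2}$ contains a unit interval on which $|W_0|^2\lesssim\ep^{1/2}\fm^2\le\fr\fm$. Combine this with \eqref{eq:W1} and \eqref{eq:Wpm}. Every $t\in[1,T']$ is then preceded, within the distance $4\ep^{-1/2}$, by a unit interval on which $|w|\lesssim(\fr\fm)^{1/2}$; for small $t$ we use $[0,1]$.

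Cut $w$ off in that interval and apply \eqref{eq:crude}. Since $|Pw|\lesssim\ep^2$, we get $|w|_t\lesssim(\fr\fm)^{1/2}+\ep^{3/2}$. Hence $\fm\lesssim(\fr\fm)^{1/2}$, that is,
$$\fm\lesssim\ep\rho+\rho^{1/2}\fm .$$
For large $N_0$ the last term is absorbed, and $\fm\lesssim\ep\rho$.
\end{proof}

\section{Broken bicharacteristics}\label{sec:rays}

We now choose $M'$ and the amplitudes $c_1,c_2$. Recall the functions $T_b$ and $A_b$ from \eqref{eq:TA}.

\begin{lemma}\label{lem:tune}
There is $b_*\in(b_c,1)$, and for each large $\ell$ there is a pair $(b_0,M')$, tending to $(b_*,M)$ as $\ell\to\infty$, such that for the mass $M'$
\begin{equation}\label{eq:res}
\omega_iT_{b_0}-j_iA_{b_0}\in2\pi\mathbb Z,\qquad i=1,2 .
\end{equation}
Moreover $T_{b_*}=2\pi$, and $\varkappa=-\pa_bA_b|_{b_0}$ is bounded above and below by positive constants.
\end{lemma}

\begin{proof}
We have $T_b\to\pi$ as $b\to1$, and $T_b\to\infty$ as $b\to b_c$. So $T_{b_*}=2\pi$ for some $b_*$. Rescaling the variable of integration by $x_b$ gives
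$$
A_b=2\int_0^1\big(1-\varsigma^2-2Mx_b(1-\varsigma^3)\big)^{-1/2}d\varsigma .
$$
Since $\pa_bx_b<0$, it follows that $\pa_bA_b<0$. The function
$$T_b-bA_b=2\int_0^{x_b}\Delta^{-1}\sqrt{1-b^2\Delta}\,dx$$
has $b$-derivative $-A_b$ and positive $M$-derivative. Hence $dT_b-b\,dA_b$ is a positive multiple of $dM$. So $(b,M)\mapsto(T_b,A_b)$ is a local diffeomorphism.

Choose an integer $n$ with $2\pi-2\pi n/\ell=A_{b_*}+O(\ell^{-1})$. Both conditions in \eqref{eq:res} follow from
$$
T_{b_0}=\frac{2\pi}{2\omega_1-\omega_2},\qquad A_{b_0}=\frac1\ell\Big(\frac{2\pi\omega_1}{2\omega_1-\omega_2}-2\pi n\Big).
$$
The right hand sides are continuous in $M'$. They converge uniformly to $(T_{b_*},A_{b_*})$, because $2\omega_1-\omega_2=1+o(1)$. Brouwer's fixed point theorem gives a solution.
\end{proof}

On the equator of $\cI$ we use the coordinates $\alpha$ and $\tilde v=v-2-b_0\alpha$. The momenta dual to them are $E(b-b_0)$ and $-E$. For the unperturbed ray leaving $(\tilde v,\alpha)$ with parameters $E,b$, define $\mathsf V$ by
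$$
E\,\mathsf V(\tilde v,\alpha,b)=-\frac12\int_\gamma(x^2u_B)(\dot\gamma,\dot\gamma).
$$
By Lemma~\ref{lem:Xray} and \eqref{eq:res}, $\mathsf V$ is invariant under translation of $(v,\alpha)$ by $(T_{b_0},A_{b_0})$, and
$$
\mathsf V(\tilde v,\alpha,b_0)=\re\sum_iC_ie^{-i(\omega_i\tilde v-k_i\alpha)},\qquad k_i=j_i-b_0\omega_i .
$$
Here $|C_i|$ is comparable to $\ell^{-2}|c_i|$. Both $k_2^2-k_1^2$ and $\omega_1k_2-\omega_2k_1=\ell(2\omega_1-\omega_2)$ are large. So we can choose $|c_i|\lesssim\ep$ such that, at $(0,0,b_0)$,
\begin{equation}\label{eq:V}
\mathsf V=0,\qquad \pa_\alpha\mathsf V=0,\qquad \pa_\alpha^2\mathsf V=\ep,\qquad \pa_{\tilde v}\mathsf V=\ep .
\end{equation}
Indeed, the first and third conditions determine $\re C_1,\re C_2$, and the other two determine $\im C_1,\im C_2$. This is the reason for using two waves.

\begin{prop}\label{prop:ray}
Suppose the conclusion of Proposition~\ref{prop:long} holds with $T_*=T$. Then $\hat g$ has an equatorial broken null geodesic which leaves $\cI$ at $v=2+o(1)$ and is defined up to $t=T-2$. All its reflections are transversal, with $b=b_0+o(1)$. At each reflection its energy $E$ exceeds the previous value by a factor of at least $1+\ep/2$.
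\end{prop}

\begin{proof}
The equatorial hypersurface is totally geodesic, by symmetry. At a reflection the tangential covector is preserved. So the broken geodesics are the orbits of the map which sends the tangential covector at one reflection to that at the next.

The Hamiltonian $\frac12\hat g^{-1}$ is perturbed by $-\frac12(x^2u_B)(\dot\gamma,\dot\gamma)$, up to an error $\lesssim\ep\rho$. By first order perturbation theory, the map is the displacement by the Hamilton vector field of $E\mathsf V$, followed by the unperturbed map, up to an error $\lesssim\ep\rho$. We subtract the translation $(T_{b_0},A_{b_0})$ at each step, and we recall that $\pa_bT_b=b\,\pa_bA_b$. Denoting new values by a star, we get
\begin{align*}
\tilde v^*-\tilde v&=-\mathsf V+(b-b_0)\mathsf V_b+O((b^*-b_0)^2),\\
\alpha^*-\alpha&=\mathsf V_b-\varkappa(b^*-b_0)+O((b^*-b_0)^2),\\
b^*-b&=-\mathsf V_\alpha-(b-b_0)\mathsf V_{\tilde v},\\
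E^*/E&=1+\mathsf V_{\tilde v},
\end{align*}
each with an additional error $\lesssim\ep\rho$.

Put $p_\pm=\alpha\mp(\varkappa/\ep)^{1/2}(b-b_0)$. Let $\eta=\ell^{-N_1}$, where $N_1$ is an absolute constant so large that the factors $\ell^C$ hidden in $\lesssim$ are at most $\eta^{-1/2}$. Take $N_0\ge6N_1$. On the box
$$|\tilde v|\le\eta^4,\qquad |p_\pm|\le\eta^3,$$
Taylor's formula and \eqref{eq:V} give
\begin{gather*}
\tilde v^*=(1-\ep)\tilde v+O(\ep\eta^5),\qquad
p_\pm^*=(1\pm\sqrt{\varkappa\ep})\,p_\pm+O(\ep^{1/2}\eta^{7/2}),\\
E^*/E=1+\ep+O(\ep\eta^2).
\end{gather*}
So an orbit can leave the box only through $p_+>\eta^3$ or through $p_+<-\eta^3$. If $p_+=\pm\eta^3$, it leaves on the corresponding side at the next step.

Start with $\tilde v=p_-=0$ and $p_+\in[-\eta^3,\eta^3]$. Consider the set of initial values whose orbits leave through a given side before the final time. These two sets are open and disjoint, and each contains an endpoint of the interval. By connectedness, some orbit never leaves the box. It has the stated properties.
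\end{proof}

\section{Norm inflation}\label{sec:inflation}

It remains to turn the blueshift into growth of a Sobolev norm. Let $\gamma$ be the ray of Proposition~\ref{prop:ray}, with covector $\xi$, and let $E(t)=-\xi(\pa_v)$. Then $|\xi|$ is comparable to $E$, and $E$ changes by a factor $1+o(1)$ between reflections. Choose $T_1\in[T-4,T-3]$ such that $\gamma(T_1)\notin\cI$. Successive reflections are $2\pi+o(1)$ apart, so
\begin{equation}\label{eq:blue}
E(T_1)/E(3)\ge e^{\ell/15}.
\end{equation}
In the next proposition $\ell$ is fixed, and $\nu\to\infty$.

\begin{prop}\label{prop:beam}
For $\delta'>0$ there are solutions $g_\nu$ on $\{t\le T_1,\ x\le x_1\}$, which extend to $\{t\le3,\ x\le2x_+(M)\}$, with the following properties. Their boundary metrics equal $h$ outside $|v-2|\le\frac12$, and tend to $h$ in $H^{s+2}$. As $\nu\to\infty$,
\begin{gather*}
\sup_t\|\cU_\nu-\cU\|_{s-1,t}\to0,\qquad
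\limsup_\nu\,\sup_{t\le3}\|\cU_\nu-\cU\|_{s,t}\le\delta',\\
\liminf_\nu\|K_\nu-K\|_{s,T_1}\ge c\,\delta'\,\big(E(T_1)/E(3)\big)^s .
\end{gather*}
The constant $c>0$ depends only on $M$ and $s$.
\end{prop}

\begin{proof}
Let $\varphi_0$ be a complex function on $\cI$ near the initial point of $\gamma$. At that point let it vanish, have differential $\xi|_{T\cI}$, and have a positive definite imaginary Hessian. With a cutoff $\zeta$ and a constant $c_1'$, put
$$
h_\nu=h+c_1'\,\nu^{-s-9/4}\re(\zeta e^{i\nu\varphi_0})\,d\vartheta\,d\alpha .
$$
By Proposition~\ref{prop:local}(i), the solution $g_\nu$ exists for large $\nu$. The differences $a=\nu^s(\Gamma_\nu-\Gamma)$ and $k=\nu^s(K_\nu-K)$ satisfy
\begin{equation}\label{eq:rough}
\|(a,k)\|_{i,t}\le C_i\nu^{i+d}\qquad\text{for all }i .
\end{equation}
Since $s$ is large, $(a,k)$ solves the linearization of \eqref{eq:system} and \eqref{eq:bc} at $g$, up to errors $O(\nu^{-1})$ in the norms used below.

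The symbol of the linearized Cotton tensor at a time-like covector $\xi$ vanishes only on tensors of the form $\xi\cdot\xi'+c\,h_0$. The tensor $d\vartheta\,d\alpha$ is not of this form, because $\xi_\vartheta=0$ and $\xi_v\ne0$. So the Dirichlet datum for $k^{\rm m}$ has a non-zero leading term $\nu^{3/4}e^{i\nu\varphi_0}$. The Neumann datum for $k^{\rm e}$ has the same form, with one more power of $\nu$. The datum for $a$ has one power less.

If the terms containing $a$ are dropped, the equation for $k$ says that $\nabla^a\nabla_ak$ is of order zero in $k$. Let $k^0$ be the real part of the Gaussian beam along $\gamma$ which solves this equation and the boundary conditions modulo $O(\nu^{-\infty})$. The construction, including transversal reflections, is that of Ralston \cite{Ra}; it applies unchanged because the principal part is scalar. The leading term of the beam is
$$\nu^{3/4}e^{i\nu\varphi}\,\mathsf a\,\mathbf K .$$
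Here $\mathsf a$ is the amplitude of a scalar beam, and $\mathbf K\neq0$ is parallel along $\gamma$. At a reflection the electric part of $\mathbf K$ is preserved and the magnetic part changes sign. In other words, $\mathbf K$ is transformed by the reflection in $T\cI$.

Let $a^0$ solve the linearized transport equation with source $k^0$ and with the boundary datum of $a$. The ray has non-zero angular momentum, so it is never parallel to the null vector $\pa_x$. Hence $\pa_x\varphi\ne0$ along it. One integration by parts in $x$ gains a factor $\nu^{-1}$, and gives $\|a^0\|_{1,t}=O(1)$.

The $H^1$ energy estimate from the proof of Proposition~\ref{prop:local} now gives
\begin{equation}\label{eq:approx}
\|k-k^0\|_{1,t}+\|a\|_{1,t}=O(1),
\end{equation}
whereas $\|k^0\|_{1,t}$ is of order $\nu$. Interpolating with \eqref{eq:rough} for large $i$, we get $\|(a,k-k^0)\|_{i,t}=o(\nu^i)$ for $1\le i\le s$. So it suffices to find the size of $k^0$.

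The Bianchi equation and \eqref{eq:approx} show that $\nabla^ak^0_{abcd}=O(1)$ in $L^2$. Hence $\xi^a\mathbf K_{abcd}=0$. A Weyl tensor with this property has the form $\xi_{[a}m_{b][c}\xi_{d]}$, where $m$ is a tensor on the Euclidean plane $\xi^\perp/\xi$. The norm of $m$ is preserved by parallel transport and by reflection. So $|\mathbf K|$ is comparable to a fixed multiple of $E^2$.

The current $|\mathsf ae^{i\nu\varphi}|^2\nabla\re\varphi$ is conserved to leading order, also at reflections. So the $L^2(\Sigma_t)$ norm of $\nu^{3/4}\mathsf ae^{i\nu\varphi}$ is comparable to a fixed multiple of $E^{-1/2}$. Altogether, when $\gamma(t)\notin\cI$, the quantity $\nu^{-s}\|k^0\|_{s,t}$ is comparable for large $\nu$ to a fixed multiple of $E(t)^{s+3/2}$. The constants of comparison depend only on $M$ and $s$, and the upper bound holds for all $t$. A suitable choice of $c_1'$ completes the proof.
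\end{proof}

\begin{thm}\label{thm:final}
The assertions of Theorem~\ref{thm:main} hold. Moreover, the solution can be continued to the past so that it equals $g_{M'}$ at early times, with $|M'-M|<\delta$, and so that its boundary metric differs from $h_0$ only during a time interval of length independent of $\delta$.
\end{thm}

\begin{proof}
We may assume that $1/\delta$ is larger than twice the value of $N_s$ for $g_M$. Let $C_*$ be the constant of Lemma~\ref{lem:norms}. Choose $M'$ and $c_1,c_2$ as in Section~\ref{sec:rays}, and let $g$ be as in Section~\ref{sec:long}. We use $\Sigma_3$ as the initial slice, and translate time at the end. By \eqref{eq:early}, and since $M'\to M$, we have $\|\cU-\cU_M\|_{s,3}<\delta/2$ for large $\ell$.

Let $T_*\ge4$ be the supremum of the times, not exceeding $T$, up to which $g$ exists on $x\le x_1$ with
\begin{equation}\label{eq:boot}
\|\cU-\cU_0\|_{6,t}\le\ep^{3/4},\qquad N_s(t)\le1/\delta .
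\end{equation}
The first bound keeps $\{x=x_1\}$ space-like, because $\Delta(x_1)$ is comparable to $-\ep^{1/2}$. By Lemma~\ref{lem:norms}, $\|\cU\|_{s,t}\le C_*$ on this interval. So Proposition~\ref{prop:long} applies, and any bounded number of derivatives of $\hat g-\hat g_0$ are $\lesssim\ep$ on $x\le x_+$.

In the layer $x_+\le x\le x_1$ they are $\lesssim\ep+\ep^{1/2}\ep^{3/4}$, by the mean value theorem, \eqref{eq:boot} and interpolation. Thus $\|\cU-\cU_0\|_{6,t}\lesssim\ep$ for $t\le T_*-1$. By Proposition~\ref{prop:local}(ii), the solution continues to $T_*+1$ with a bound of the same form. Therefore either $N_s(T_*)=1/\delta$, or $T_*=T$. In both cases, interpolation between \eqref{eq:boot} and the bound $C_*$ shows that $\|\cU-\cU_M\|_{s-1,t}<\delta/2$ for $t\le T_*$, if $\ell$ is large.

In the first case $g$ is the required solution. In the second case, apply Propositions~\ref{prop:ray} and \ref{prop:beam} with $\delta'=\delta/4$. For large $\nu$ the solution $g_\nu$ satisfies (i) and (ii) of Theorem~\ref{thm:main}, and its boundary metric is $h_0$ for $v\ge3$. By \eqref{eq:blue}, if $\ell$ was taken large enough, then
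$$
\|K_\nu\|_{s,T_1}\ge\tfrac18c\,\delta\,e^{s\ell/15}-C_*>C_* .
$$
By Lemma~\ref{lem:norms}, the quantity $N_s$ for $g_\nu$ exceeds $1/\delta$ at some time $t\le T_1$. This time is later than $3$, by \eqref{eq:early} and Proposition~\ref{prop:beam}. This proves (iii).
\end{proof}

\end{document}
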